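\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\df}{\mathrm{def}}
\newcommand{\eps}{\varepsilon}

\title{The chromatic index of unit interval and interval graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the edge coloring problem for unit interval and interval graphs, whose complexity was left open in Johnson's 1985 guide to graph restrictions. We prove that an interval graph of sufficiently large maximum degree $\Delta$ is $\Delta$-edge-colorable unless some closed neighborhood has more edges than $\Delta$ matchings can cover. This confirms, for interval graphs of large degree, a conjecture of de Figueiredo, Meidanis, and de Mello. It follows that the chromatic index of every interval graph, with no restriction on the degree, can be computed in linear time. Previously, no polynomial algorithm was known even for unit interval graphs.

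\vspace*{.2\baselineskip}
\noindent{\bf Keywords:} interval graphs, unit interval graphs, chromatic index, overfull subgraphs, powers of paths.
\end{abstract}

\section{Introduction}

An \emph{interval model} is a finite family of intervals of the real line, and its intersection graph is an \emph{interval graph}. When the intervals all have one length, it is a \emph{unit interval} graph. The \emph{chromatic index} $\chi'(G)$ of a graph $G$ is the least number of colors in a coloring of its edges in which adjacent edges receive different colors. Vizing~\cite{Vizing} proved that $\chi'(G)\in\{\Delta,\Delta+1\}$, where $\Delta$ is the maximum degree, and Holyer~\cite{Holyer} proved that choosing between these values is NP-complete.

Representation problems for unit interval graphs are well understood. For instance, Soulignac~\cite{Soulignac} finds in quadratic time the smallest power of a path $P_q^k$ that contains a given unit interval graph $G$ as an induced subgraph. Such a representation yields an edge coloring, because the edges of $P_q^k$ of each length form a union of paths. This coloring has $2k$ colors, so it is optimal when $\Delta=2k$, but in general $2k$ can be much larger than $\Delta$. In fact, edge coloring is one of the few classical problems that these models have not settled. Its complexity on interval graphs is marked as open in Johnson's table~\cite{Johnson} and in the recent revision of that table~\cite{Revising}.

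There is an evident obstruction. Suppose that $\Delta=2k$ and that $u$ has degree $\Delta$. Every matching has at most $k$ edges inside the closed neighborhood $N[u]$, whereas a clique on $\Delta+1$ vertices has $k\Delta+k$ edges. Hence $\chi'(G)=\Delta+1$ if $N[u]$ contains fewer than $k$ pairs of nonadjacent vertices. In that case we call $N[u]$ an \emph{overfull neighborhood}. De Figueiredo, Meidanis, and de Mello conjectured that there is no other obstruction for unit interval graphs~\cite{FMM97} and, more generally, for chordal graphs~\cite{FMM00}.

For interval graphs the conjecture holds when $\Delta$ is odd~\cite{FMM97,FMM99,Bojarshinov}. For even $\Delta$ it is known in special cases, such as graphs with a universal vertex~\cite{Plantholt}, unit interval graphs that are split~\cite{OMS} or have at most three maximal cliques~\cite{FMM97}, and unit interval graphs with no twin vertices of maximum degree~\cite{FMMO}.

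\subsection{Contributions and outline}

\begin{theorem}\label{thm:main}
There is a constant $\Delta_0$ such that an interval graph $G$ of maximum degree $\Delta\geq\Delta_0$ has $\chi'(G)=\Delta+1$ if and only if it has an overfull neighborhood.
\end{theorem}

\begin{theorem}\label{thm:alg}
The chromatic index of an interval graph with $n$ vertices and $m$ edges can be computed in $O(n+m)$ time.
\end{theorem}

The proof splits $G$ into well connected classes. Inside a class, the only obstacle to a coloring is parity. Between two consecutive classes lies a bottleneck, which we call a junction. We show that every junction has a coloring in which about half of the colors cross an odd number of times. This common value lets us color the junctions separately and then glue them by permuting colors.

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:junction} solves the parity problem of one junction. Section~\ref{sec:decomp} defines the classes, Section~\ref{sec:outline} colors the edges between them, and Section~\ref{sec:extension} colors the edges inside them. Section~\ref{sec:algorithm} proves Theorems~\ref{thm:main} and~\ref{thm:alg}, and Section~\ref{sec:remarks} lists open problems.

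Several ingredients are borrowed. The labeling of Lemma~\ref{lem:labels} is the pullback technique of~\cite{FMM97,FMM99}. Repairing color classes along short alternating paths goes back to Perkovi\'c and Reed~\cite{PR}. Section~\ref{sec:junction} uses Kempe changes with many spare colors, in the tradition of Tashkinov~\cite{Tashkinov}. Two deep theorems, due to Kahn~\cite{Kahn} and Keevash~\cite{Keevash}, are used as black boxes.

\subsection{What does the algorithm output?}

The algorithm returns the number $\chi'(G)$. When $\Delta\geq\Delta_0$ and the answer is $\Delta+1$, it also returns an overfull neighborhood. We do not claim that an optimal coloring is built within the same time. The constant $\Delta_0$ is enormous. Below $\Delta_0$ we use dynamic programming, which does not depend on the conjecture.

\section{Preliminaries}\label{sec:prelim}

We fix a model of $G$ whose intervals are closed and have distinct extremes, and we identify each vertex $v$ with its interval $[s(v),t(v)]$. We write $a\prec b$ when $a$ lies entirely to the left of $b$, where $a$ and $b$ are intervals or points. The vertices are listed by their beginning points. If a vertex is adjacent to a later one, then it is adjacent to all those in between. So adjacent vertices are at most $\Delta$ positions apart. A \emph{window} is a set of $O(\Delta)$ consecutive vertices, where the implicit constant is absolute.

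A vertex $v$ has $\Delta-d(v)$ \emph{holes}. For $v\in Y\subseteq V(G)$, let $N_Y[v]=N[v]\cap Y$ and $\df_Y(v)=\Delta+1-|N_Y[v]|$. Thus $\df_Y(v)$ counts the holes of $v$ and its edges leaving $Y$. Put $\df(Y)=\sum_{v\in Y}\df_Y(v)$. In a partial edge coloring, a vertex \emph{sees} the colors of its edges and \emph{misses} the others.

The following is immediate from Hall's theorem.

\begin{observation}\label{obs:hall}
A bipartite graph with $N$ vertices on each side has a perfect matching if the vertices on one side have at most $a$ nonneighbors on the other, those on the other side have at most $b$, and $a+b\leq N$.
\end{observation}

\begin{theorem}[Kahn~\cite{Kahn}]\label{thm:kahn}
For every $\eta>0$ there are $\gamma>0$ and $D_0$ with the following property. Consider a hypergraph with edges of size at most $3$ and maximum degree at most $D$, where $D\geq D_0$, in which any two vertices share at most $\gamma D$ edges. If every edge has a list of at least $(1+\eta)D$ colors, then the edges can be colored from their lists so that intersecting edges receive different colors.
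\end{theorem}

\begin{theorem}[Keevash~\cite{Keevash}]\label{thm:keevash}
There are $\eta>0$ and $N_0$ with the following property. Let $H$ be a graph on $N\geq N_0$ vertices, and let $C$ be a set of at most $N$ colors. Suppose every vertex $v$ has a list $L(v)\subseteq C$ with $|L(v)|=d_H(v)\geq(1-\eta)N$. Suppose also that the number of lists containing any given color of $C$ is even and at least $(1-\eta)N$. Then $H$ has a proper edge coloring in which every vertex $v$ sees exactly $L(v)$.
\end{theorem}

This is the nearly complete case of the theorem on generalized partite decompositions~\cite[Theorem~7.8]{Keevash}. To see this, add $C$ to $H$ as an independent set and join each $v$ to $L(v)$. The desired coloring is a decomposition into triangles with two vertices in $V(H)$ and one in $C$. The equalities $|L(v)|=d_H(v)$ and the parity hypothesis are the divisibility conditions. The lower bounds imply typicality when $\eta$ is small.

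\begin{lemma}[\cite{FMM99}]\label{lem:labels}
The vertices of $G$ can be labeled with $\Delta+1$ labels so that no closed neighborhood repeats a label. Consequently, $\chi'(G)=\Delta$ when $\Delta$ is odd.
\end{lemma}

\begin{proof}
Label greedily in the listed order. Given $v$, let $w$ be the first vertex that contains $s(v)$. Every earlier vertex within distance two of $v$ belongs to $N[w]$, as does $v$. So at most $\Delta$ labels are excluded. For odd $\Delta$, color $K_{\Delta+1}$ with $\Delta$ colors and give each edge of $G$ the color of its pair of labels.
\end{proof}

From here through Section~\ref{sec:extension}, \textbf{$\Delta=2k$ is large and $G$ has no overfull neighborhood}. The next lemma finds a deficiency of $k$ at the left end of any vertex set. Its mirror image holds as well.

\begin{lemma}\label{lem:end}
Let $\emptyset\neq Y\subseteq V(G)$ and $e\leq\min_{v\in Y}t(v)$. Let $K_e$ be the set of vertices of $Y$ that contain $e$. Suppose that $e=\min_{v\in Y}t(v)$ or that $|K_e|>k$. Let $u\in K_e$ have the largest ending point. Then either
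\begin{enumerate}[(i)]
\item $\sum_{v\in K_e}\df_Y(v)\geq k$, or
\item $N_Y[u]$ has $\Delta+1$ vertices and contains at least $k$ pairs $a\prec b$, and $\df_Y(a)$ is at least the number of these pairs whose first member is $a$.
\end{enumerate}
Moreover, $N_Y[a]\subseteq N_Y[u]$ if $a\in K_e$ or $a$ is the first member of such a pair.
\end{lemma}

\begin{proof}
In the last statement $t(a)\leq t(u)$. So every neighbor of $a$ in $Y$ meets $[e,t(u)]\subseteq u$, which proves that statement.

If $|K_e|\leq k$, then the vertex ending at $e$ has closed neighborhood $K_e$ in $Y$, and (i) holds. If $|K_e|>k$ and $|N_Y[u]|\leq\Delta$, then $\df_Y(v)\geq1$ for every $v\in K_e$, and (i) holds again. Otherwise $N_Y[u]=N[u]$ has $\Delta+1$ vertices and is not overfull, which gives (ii).
\end{proof}

\begin{lemma}\label{lem:def}
Every nonempty $Y\subseteq V(G)$ has $\df(Y)\geq\Delta$.
\end{lemma}

\begin{proof}
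Let $n_i$ be the number of vertices of $Y$ with label $i$ in Lemma~\ref{lem:labels}. The edges between two labels form a matching. Hence
\[
\df(Y)\geq\Delta|Y|-2\sum_{i<j}\min\{n_i,n_j\}=\sum_{i<j}|n_i-n_j|.
\]
This is at least $\Delta$ unless all the $n_i$ are equal. So we may assume that $|Y|=\Delta+1$ or $|Y|>2\Delta$.

Let $|Y|=\Delta+1$. Then either $\df_Y(v)\geq1$ for all $v\in Y$, or $Y$ is a closed neighborhood and has at least $k$ nonadjacent pairs. Both cases give the bound.

Let $|Y|>2\Delta$. Lemma~\ref{lem:end} and its mirror image give two vertices $u,u'$ and two sets, each of total deficiency at least $k$. A vertex $a$ in both sets would satisfy $u'\in N_Y[a]\subseteq N_Y[u]$. Then every vertex of $Y$ would meet $u$ or $u'$, and $|Y|\leq2\Delta$. So the two sets are disjoint.
\end{proof}

\section{Balanced colorings of a junction}\label{sec:junction}

A \emph{junction} is a loopless multigraph with three pairwise nonadjacent \emph{terminals} $L$, $R$, and $O$. Its other vertices are \emph{nodes}. An edge is \emph{inner} if it joins two nodes, and \emph{outer} otherwise. We require that every node have degree exactly $\Delta$ and at most $s=k/100$ inner edges.

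A \emph{coloring} of a junction assigns the colors $1,\ldots,\Delta$ to its edges so that every node sees each color once. Colorings exist: color the inner edges greedily, and then fill in the outer ones. The \emph{weight} $w_T$ of a terminal $T$ is the number of colors that appear an odd number of times at $T$. Clearly $w_T\equiv d(T)\pmod2$. We call $T$ \emph{open} if at least $k$ edges leave every vertex set that contains $T$ and no other terminal.

For two colors $\alpha$ and $\beta$, the edges with these colors split into \emph{chains}. A chain is either a cycle of nodes, or a path of nodes whose two end edges go to terminals. \emph{Swapping} a chain exchanges its two colors. This flips the parities of both colors at $T$ if exactly one end of the chain is at $T$, and otherwise it changes no parity at $T$. In particular, $w_T$ is preserved whenever $\alpha$ and $\beta$ have different parities at $T$.

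\begin{lemma}\label{lem:junction}
Let $L$ be open, and let $w\in\{k-1,k,k+1\}$ satisfy $w\equiv d(L)\pmod2$. Then the junction has a coloring with $w_L=w$. If $R$ is open too, then there is such a coloring with $|w_R-k|\leq1$.
\end{lemma}

\begin{proof}
Suppose that $R$ is open. Given a coloring, let $E$ be the set of all colors that have one fixed parity at $R$. We prove two claims.
\begin{enumerate}[(a)]
\item If $|E|\geq k+1$, then $|E|$ can be decreased by two.
\item If $|E|\geq k+2$ and $|w_L-k|\leq1$, then $|E|$ can be decreased by two without changing $w_L$.
\end{enumerate}
The lemma follows by repeating (a) with the roles of $L$ and $R$ exchanged, and then repeating (b).

Suppose a claim fails. Call a coloring \emph{tied} if it has the same value of $|E|$ and, in case (b), the same value of $w_L$. In a tied coloring we give each color one of two \emph{types}. In case (b) the type is its parity at $L$. In case (a) the types are arbitrary, but not constant on $E$. Either way, $E$ contains both types. Every tied coloring satisfies:
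\begin{equation}\label{eq:star}
\text{no chain of two colors of $E$ with different types has exactly one end at $R$.}
\end{equation}
Indeed, swapping such a chain would prove the claim. Write $E=E_0\cup E_1$ according to the types, with $|E_1|\geq k/2$. Let $X$ be the set of nodes that have more than $s$ edges to $R$ with colors in $E_1$.

\emph{Step 1: no edge with a color in $E_1$ joins a node $v\in X$ to $L$ or $O$.} Suppose that one does, with color $\beta'$, and take $\alpha\in E_0$. If the $\alpha$-edge at $v$ is outer, then \eqref{eq:star} fails at $v$, for $\alpha$ together with either $\beta'$ or a color of $E_1$ that joins $v$ to $R$.

So the $\alpha$-edge is an inner edge $vu$. Some $\beta\in E_1$ joins $v$ to $R$ and is outer at $u$. By~\eqref{eq:star} it also joins $u$ to $R$. Swap the chain $R,v,u,R$. No parity changes, and now the $\alpha$-edge at $v$ is outer. This is the previous case.

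Hence a node in $X$ has at least $|E_1|-s$ edges to $R$ with colors in $E_1$. A node outside $X$ has at least $|E_1|-2s$ such edges to $L$ or $O$. In particular, $X$ stays the same if we recolor a bounded number of edges at each node without changing any parity. The edges that leave $X\cup\{R\}$ form the \emph{boundary}.

\emph{Step 2: no color of $E$ appears on the boundary.} Suppose $\alpha\in E_0$ does. By Step~1, some $\beta\in E_1$ joins the end of that edge in $X$, if there is one, to $R$, and joins its end among the other nodes, if there is one, to $L$ or $O$. This contradicts~\eqref{eq:star}.

Next, any $\alpha\in E$ that is absent from the boundary can be \emph{cleaned}, meaning that afterwards it joins every node of $X$ to $R$. For each $\alpha$-edge $vu$ inside $X$, take a color of $E_1$ that joins both $v$ and $u$ to $R$, and swap the chain $R,v,u,R$. This changes no parity and no boundary edge.

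Now suppose $\beta\in E_1$ appears on the boundary, and clean some $\alpha\in E_0$. The $(\alpha,\beta)$-chain through that boundary edge has an end at $R$. By~\eqref{eq:star}, both its ends are at $R$. Swapping it changes no parity and puts $\alpha$ on the boundary, which we have excluded.

Step~2 holds in every tied coloring. Thus the nodes of $X$ have at least $|E|-s$ edges to $R$ with colors in $E$, and the other nodes have none. So $X$ also stays the same if, besides a bounded number of recolorings at each node, one color of $E$ is replaced.

\emph{Step 3.} The boundary has at least $k$ edges, while at most $k-1$ colors lie outside $E$. So some $\gamma\notin E$ appears twice on the boundary. Clean a color $\alpha\in E$ whose type differs from that of $\gamma$. Consider the $(\alpha,\gamma)$-chain through a boundary edge of color $\gamma$. Whenever this chain enters $X\cup\{R\}$, it ends at $R$ at once or after one more edge.

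If both its ends are at $R$, then swapping it changes no parity and puts $\alpha$ on the boundary. Otherwise it contains only one boundary edge. Swapping it then gives a tied coloring in which $\gamma$ replaces $\alpha$ in $E$, and $\gamma$ still appears on the boundary. Both cases contradict Step~2.
\end{proof}

\section{The classes of an interval graph}\label{sec:decomp}

Fix constants $1\gg\beta\gg\eps\gg\delta>0$, each sufficiently small in terms of the previous ones, and let $\Delta$ be large in terms of all of them. The notation $O(\cdot)$ hides absolute constants. The notation $O_\eps(\cdot)$ hides constants that depend on $\beta$ and $\eps$ but not on $\delta$, and $O_\delta(\cdot)$ may depend on all three. Put $q=\lfloor\eps\Delta\rfloor$.

\subsection{Cells and groups}

A vertex is \emph{heavy} if its degree exceeds $\Delta-q$, and \emph{light} otherwise. Replace each hole of a heavy vertex by an edge to a new \emph{leaf}, and call the resulting graph $G^+$. Leaves are light. They belong to the windows of their neighbors, but do not count toward the size of a window.

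Take a maximal family of disjoint cliques, each consisting of $q$ heavy vertices. These cliques are the \emph{absorbers}. The remaining heavy vertices are the \emph{outsiders}.

\begin{lemma}\label{lem:outsiders}
Every vertex has at most $4q$ neighbors that are outsiders. Every window contains $O(q)$ outsiders.
\end{lemma}

\begin{proof}
No $q$ outsiders form a clique. So fewer than $2q$ outsiders contain an extreme of a given vertex $w$. Among the outsiders lying inside $w$, let $a$ end first. Its neighbors among them form a clique with it. Since $a$ is heavy and $N[a]\subseteq N[w]$, it has fewer than $q$ nonneighbors among them. This proves the first statement. For the second, count the edges of $G$ at the outsiders of the window in two ways.
\end{proof}

Cut the list of vertices of $G$ into runs of $q$ consecutive vertices, the last possibly shorter. A \emph{cell} is either an absorber or the set of light vertices of one run. A window meets $O(1/\eps)$ cells, each of size at most $q$. Hence there is an absolute constant $c>0$ such that:
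\begin{equation}\label{eq:cells}
\begin{gathered}
\text{among any $\Delta/2$ edges from one vertex to cells,}\\
\text{at least $cq$ go to each of at least $c/\eps$ cells.}
\end{gathered}
\end{equation}
By Lemma~\ref{lem:outsiders} and~\eqref{eq:cells}, each outsider has a \emph{home} cell that contains at least $cq$ of its neighbors.

Each absorber forms a \emph{group} with the outsiders whose home it is. All other vertices of $G^+$ form one more group, the \emph{ground} group. A window meets $O(1/\eps)$ groups.

\subsection{Links, pieces, and special vertices}

A \emph{link} between two groups is a set of $\Delta-1$ edges between them with maximum degree at most $\delta\Delta$.

Start with $Z=\emptyset$, and repeat the following while possible. Choose an unbroken pair of groups that are joined by an edge of $G^+$ but have no link in $G^+-Z$. Take a maximal set of edges of $G^+-Z$ between them with maximum degree at most $\lfloor\delta\Delta\rfloor$. Add to $Z$ the vertices that reach this degree, and declare the pair \emph{broken}.

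Each step adds $O(1/\delta)$ vertices to $Z$, and each pair is broken at most once. So every window contains $O_\eps(1/\delta)$ vertices of $Z$. In $G^+-Z$, a broken pair is joined by fewer than $\Delta$ edges, of maximum degree at most $\delta\Delta$.

Delete the vertices of $Z$ from their cells and groups. Connect two groups if they form an unbroken pair with a link in $G^+-Z$. The vertex sets of the resulting components are the \emph{classes}. One is the \emph{ground class}, and the others are the \emph{pieces}. A piece consists of heavy vertices and induces a connected graph. For some $\mu=O_\eps(\delta)$ with $\mu\geq\delta$, every vertex outside $Z$ has at most $\mu\Delta$ edges leaving its class.

For a piece $P$, let $p$ be the least ending point in $P$, and let $K$ be the set of vertices of $P$ that contain $p$. This is the closed neighborhood in $P$ of the vertex that ends at $p$. Thus
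\begin{equation}\label{eq:K}
|K|\geq\Delta+1-\mu\Delta.
\end{equation}
Add to $P$ each vertex of $Z$ that has at least $(1-2\mu)\Delta$ neighbors in $K$. Such a vertex is heavy, and from now on it counts as an outsider. The other vertices of $Z$ are \emph{special}; we delete their leaves. All remaining vertices are \emph{ordinary}.

By~\eqref{eq:K}, every vertex that contains $p$ now belongs to $P$. Number the pieces $P_1,\ldots,P_\ell$ so that their points satisfy $p_1<\cdots<p_\ell$, and put $p_0=-\infty$ and $p_{\ell+1}=\infty$. The interval $(p_j,p_{j+1})$ is \emph{gap $j$}. Since $P_j$ is connected, it lies inside $(p_{j-1},p_{j+1})$. Each special vertex, and each vertex of $G$ in the ground class, lies inside one gap.

\subsection{Outlines}

The edges from one special vertex to one class form a \emph{bundle}. A special vertex has at most three bundles. A bundle is \emph{large} if it has at least $\Lambda\delta\Delta$ edges, where $\Lambda$ is a large constant that depends only on $\beta$ and $\eps$.

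A \emph{port} of an ordinary vertex is an incident edge that leaves its class and is not in a large bundle. The bounds above give:
\begin{equation}\label{eq:ports}
\begin{gathered}
\text{an ordinary vertex has at most $2\mu\Delta$ ports,}\\
\text{and a window meets $O_\eps(\Delta)$ ports.}
\end{gathered}
\end{equation}
For the second bound, observe that the $O_\eps(1/\delta)$ nearby vertices of $Z$ each contribute $O_\eps(\delta\Delta)$ ports.

An \emph{outline} consists of two things. The first is a proper $\Delta$-coloring of the ports and of the edges between special vertices. The second is a set of $|B|$ colors for each large bundle $B$. We require:
\begin{enumerate}[({out}$_1$)]
\item at each special vertex, the sets of its large bundles are disjoint from each other and from the colors that it sees;
\item each color appears on $O_\eps(1)$ of the ports that meet any window;
\item for each piece $P$ and color $\alpha$, the number of ports of $P$ colored $\alpha$, plus the number of large bundles to $P$ whose sets contain $\alpha$, is congruent to $|P|$ modulo $2$.
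\end{enumerate}

\section{Construction of an outline}\label{sec:outline}

We build one junction for each gap. An edge of $G$ whose ends are not in a common class \emph{lies} in the gap that contains the intersection of its ends. A hole of a special vertex lies in the gap of that vertex. A hole of $v\in P_j$, that is, an edge from $v$ to a leaf, lies in gap $j-1$ if $v\prec p_j$ and in gap $j$ otherwise.

\subsection{Distributing the holes}

To make the terminals open, we \emph{transfer} some holes from one side of $p_j$ to the other. This is done for each piece separately, ignoring the transfers made for other pieces.

Fix $P=P_j$, with its point $p$ and clique $K$. Let $W$ be a set of special vertices in gap $j-1$. Define $b^-(W)$ as the sum of two numbers:
\begin{itemize}
\item the number of edges of $G$ in that gap with exactly one end in $P\cup W$;
\item the number of holes in that gap that belong to $P\cup W$ or were transferred into it.
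\end{itemize}
Define $b^+(W)$ in the same way for gap $j$.

\begin{lemma}\label{lem:transfer}
Holes can be transferred across $p$, all in one direction, so that $b^-(W)\geq k$ and $b^+(W')\geq k$ for all $W$ and $W'$. The transferred holes belong to vertices of one window. They all belong to $P$, except for at most $1/\mu^2$ that belong to special vertices with at least $\Delta-k/2-\mu\Delta$ neighbors in $P$.
\end{lemma}

\begin{proof}
Before any transfer, Lemma~\ref{lem:def} gives
\begin{equation}\label{eq:sum}
b^-(W)+b^+(W')=\df(P\cup W\cup W')\geq2k.
\end{equation}
Suppose that the minimum $b$ of $b^-$, attained at $W$, is less than $k$. The argument for $b^+$ is the mirror image.

Let $Y$ consist of $P\cup W$ and all the vertices $v$ of $G$ with $t(v)\geq p$. Apply Lemma~\ref{lem:end} with $e$ equal to the smaller of $p$ and the least ending point in $Y$. A vertex $v\in Y$ that is not to the right of $p$ belongs to $P\cup W$. For such a vertex, each unit of $\df_Y(v)$ is either counted in $b^-(W)$ or is a hole of $P$ in gap $j$. So we find $k-b$ holes of $P$ to transfer in case (i) of that lemma. The same holds in case (ii) if at least $k$ of the pairs have a first member that is not to the right of $p$.

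Otherwise some pair satisfies $p\prec a\prec a'$. Then $u$ contains $p$, so $K\subseteq N[u]$. For $v\in N[u]$ with $p\prec v$, let $m_v$ be its number of nonneighbors in $K$. These numbers add up to less than $k$, since they count pairs whose first member contains $p$.

Consider any pair in $N[u]$ with $p\prec a\prec a'$. We have $m_a\leq m_{a'}$, and so $m_a<k/2$. By~\eqref{eq:K}, $a$ has at least $\Delta-k/2-\mu\Delta$ neighbors in $K$. Therefore $a$ is in $P$ or is special. If $a$ is special, then it was not added to $P$, so $m_{a'}\geq m_a>\mu\Delta$. There are at most $1/\mu^2$ such pairs. Moreover, $\df_Y(a)$ counts only holes. Taking one unit of deficiency for each of $k$ pairs, we again find $k-b$ holes of the required kinds.

After the transfer, the minimum of $b^-$ is exactly $k$. If $W'$ omits a special vertex that lost a hole, then the edges from this vertex to $P$ give $b^+(W')\geq k$. For every other $W'$ the sum in~\eqref{eq:sum} is unchanged, so again $b^+(W')\geq k$.
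\end{proof}

\subsection{Coloring and gluing the junctions}

For each gap and each class, list the vertices of $G$ in that class that have ports in the gap. Cut this list into consecutive \emph{packs}, each with at most $k/100$ ports in the gap and, except for the last, at least $k/200$. The holes of special vertices that were transferred across $p_j$ form one additional pack of $P_j$, in their new gap. By~\eqref{eq:ports}, every window meets $O_\eps(1)$ packs.

The junction $J_j$ of gap $j$ has terminals $L$, $R$, and $O$, which stand for $P_j$, $P_{j+1}$, and the ground class. A terminal that stands for no class is isolated. The nodes are the packs and the special vertices of the gap. The edges are as follows.
\begin{itemize}
\item Each port that is an edge of $G$, and each edge between special vertices, joins the nodes of its ends.
\item Each hole that lies in the gap joins its node to $O$.
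\item Each edge of a large bundle joins its special vertex to the terminal of its class.
\item Each hole that a special vertex lost in a transfer is replaced by an edge to the terminal of the piece that took it.
\item Each pack is joined to the terminal of its class by enough parallel edges to have degree $\Delta$.
\end{itemize}
Every node has degree $\Delta$ and at most $k/100$ inner edges, so $J_j$ is a junction.

The terminal of a piece $P$ is open in both of its junctions. Indeed, consider a set that contains this terminal and no other. If it omits a pack of $P$ or includes a pack of another class, then at least $\Delta-k/100$ edges leave it. Otherwise Lemma~\ref{lem:transfer} applies.

\begin{theorem}\label{thm:outline}
An outline exists.
\end{theorem}

\begin{proof}
If there are no pieces, color $J_0$ arbitrarily. Otherwise we color $J_0,\ldots,J_\ell$ in turn. By Lemma~\ref{lem:junction}, we can start with $|w_R-k|\leq1$ in $J_0$.

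Let $P=P_j$, and suppose $J_{j-1}$ has been colored with $|w_R-k|\leq1$. In $J_{j-1}$, consider the edges that leave the set formed by the terminal and the packs of $P$. Let $y^-$ be the set of colors that appear an odd number of times on them. Define $y^+$ likewise for a coloring of $J_j$. Each pack sees each color once. So each of $y^-,y^+$ is either the set of colors that are odd at the corresponding terminal, or its complement. We want
\begin{equation}\label{eq:glue}
y^+=y^-\ \text{ if $|P|$ is even},\qquad y^+=\{1,\ldots,\Delta\}\setminus y^-\ \text{ if $|P|$ is odd}.
\end{equation}
The two edge sets together have even size, because an even number of edges of $G^+$ leave $P$ and each transferred hole of a special vertex is counted twice. Hence \eqref{eq:glue} prescribes for $w_L$ in $J_j$ a value in $\{k-1,k,k+1\}$ of the correct parity. Lemma~\ref{lem:junction} gives a coloring of $J_j$ with this weight, and with $|w_R-k|\leq1$ if $j<\ell$.

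We now rename the colors of $J_j$ so that \eqref{eq:glue} holds. This requires two bijections, each between sets of at least $k-1$ colors. Two kinds of identification must be avoided.

First, two ports of one vertex of $P$ that lie in different gaps must not receive the same color. A vertex with ports in both gaps contains $p_j$ or took part in the transfer. So these vertices lie in two windows, and a color appears on $O_\eps(1)$ of their ports. By~\eqref{eq:ports}, this forbids $O_\eps(\delta\Delta)$ choices for each color on either side.

Second, each transferred hole of a special vertex $a$ must receive the color of an edge from $a$ to the terminal of $P$. These holes have distinct colors, because they form one pack. By Lemma~\ref{lem:transfer}, this forbids at most $k/2+\mu\Delta$ choices for each color on one side, and at most $1/\mu^2$ on the other.

Observation~\ref{obs:hall} therefore supplies both bijections.

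Finally, give each port, and each edge between special vertices, its color in the junction. Give each large bundle the colors of its edges in the junction. Here we discard the colors of the transferred holes of its special vertex, as we may by the second condition. Conditions (out$_1$) and (out$_2$) follow from the definition of a coloring of a junction and the bound on the number of packs. Condition (out$_3$) follows from~\eqref{eq:glue}, because each discarded color was counted once on each side of $p_j$.
\end{proof}

\section{Extension of an outline}\label{sec:extension}

\begin{theorem}\label{thm:extension}
If an outline exists, then $G$ is $\Delta$-edge-colorable.
\end{theorem}

We color $G^+$ in six steps, keeping the partial coloring proper throughout. Put $r=q-\lfloor\beta q\rfloor$. The colors $1,\ldots,\Delta-r$ are \emph{low}, and the other $r$ colors are \emph{high}. The plan is to color everything except a nearly complete graph inside each absorber, and then to apply Theorem~\ref{thm:keevash}.

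\paragraph{Step 1: switches.}
In each class, choose a spanning tree of its groups and one link for each edge of the tree. Every vertex meets $O_\eps(\delta\Delta)$ edges of these links. Whenever a link edge ends at an outsider, prolong it by a new edge into the home cell of that outsider. The outsider has at least $cq/2$ edges available, and a cell receives $O_\eps(q\delta\Delta)$ new edges in total. So, by always choosing a least used end, we keep every vertex on $O_\eps(\delta\Delta)$ of the resulting paths. These edge-disjoint paths are the \emph{switches}. Each has at most three edges, and its ends are light or lie in absorbers.

Number the switches of each link from $1$ to $\Delta-1$. Switch $i$ \emph{reserves} the colors $i$ and $i+1$ at its vertices. We require that no color be reserved twice at a vertex, and that no color be reserved at a vertex that already sees it.

To achieve this, treat the links one at a time. Assign the odd numbers to an arbitrary set of switches of the right size, and then assign the even numbers to the rest. In each round a switch excludes $O_\eps(\delta\Delta)$ numbers. By (out$_2$), a color is seen or reserved at $O_\eps(1)$ nearby vertices, so a number excludes $O_\eps(\delta\Delta)$ switches. Observation~\ref{obs:hall} gives the assignment.

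Later we \emph{set} switch $i$, by coloring it alternately with $i$ and $i+1$ in one of the two possible ways. In both ways its interior vertices see both colors. The choice decides, at each end, which of the two colors is seen.

\paragraph{Step 2: large bundles.}
Color each large bundle with its prescribed set, avoiding the colors seen or reserved at the ordinary ends. An edge excludes $O_\eps(\delta\Delta)$ colors, with a constant independent of $\Lambda$. A color excludes $O_\delta(1)$ edges. So Observation~\ref{obs:hall} applies once $\Lambda$ is large.

Every uncolored edge now lies inside a class. Each ordinary vertex has $O_\eps(\delta\Delta)$ colored edges, and each color appears $O_\delta(1)$ times in a window. From here on we disregard the special vertices. By (out$_3$), in every later partial coloring:
\begin{equation}\label{eq:even}
\text{each color is missed by an even number of vertices of each piece.}
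\end{equation}

\paragraph{Step 3: edges set aside.}
Each outsider has at least $\Delta/2$ uncolored edges that go to cells and are not on switches. We let it choose $\lceil1/c\rceil$ cells as in~\eqref{eq:cells}, and $r$ of these edges into the chosen cells, called its \emph{partner edges}. We require that each cell be chosen by at most $\beta q$ outsiders. A greedy choice works: by Lemma~\ref{lem:outsiders}, only $O(1/\beta)$ nearby cells can be full, while $c/\eps$ cells are available.

Let $Q$ be an absorber, so that $|Q|=q-O_\delta(1)$. Let $x_v\leq\beta q$ be the number of partner edges at $v\in Q$, and put
\[
y_v=|Q|-1-r+x_v\in[\beta q/2,\,2\beta q].
\]
Sort $Q$ by $y_v$ and deal its vertices alternately into two \emph{halves}. The sums of $y_v$ over the halves differ by at most $2\beta q$. Increase some values by one so that both sums equal the same number $S$.

The numbers $y_ay_b/S$, for $a$ and $b$ in opposite halves, are at most $1$. They form a fractional bipartite graph with degrees $y_v$. By the integrality of flows, there is a simple bipartite graph between the halves with these degrees. The edges of $Q$ outside this bipartite graph are called \emph{free}. All edges inside a half are free, and each $v\in Q$ has $r$ or $r-1$ partner and free edges in total.

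\paragraph{Step 4: an approximate coloring.}
Let $G_1$ consist of the uncolored edges other than switch, partner, and free edges. Its maximum degree is at most $\Delta-r+1$. Every heavy vertex has degree at least $\Delta-r-O_\eps(\delta\Delta)$ in $G_1$.

We want each color to appear at most $\beta q$ times between a given cell and the outsiders. The edges of $G_1$ of this kind split into $O(q)$ matchings of size at most $q$. Distribute these matchings evenly among $\lfloor\beta q\rfloor$ new vertices, and add to each such edge the new vertex of its matching. Doing this for every cell gives a hypergraph. The new vertices have degree $O(q/\beta)<\Delta/2$, and any two vertices share $O(1/\beta)$ edges.

The list of an edge consists of the low colors that are neither seen nor reserved at its ends, together with a common set of $O_\eps(\delta\Delta)$ temporary colors. We take enough temporary colors for Theorem~\ref{thm:kahn} to apply with $\eta=\delta$. Color the hypergraph, and erase the temporary colors. Now every vertex has $O_\eps(\delta\Delta)$ uncolored edges in $G_1$, and every heavy vertex misses $O_\eps(\delta\Delta)$ low colors.

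\paragraph{Step 5: completing the low colors.}
For $\alpha=1,\ldots,\Delta-r$ in turn, we make every heavy vertex see $\alpha$. We use the operations (A) and (C) below. Each has one or two \emph{main} vertices, which miss $\alpha$, and at most four \emph{auxiliary} vertices in the same window.

Each operation removes at least one pair formed by a heavy vertex and a low color that it misses. Only (A) can create such a pair; it creates at most one, and never at an outsider. So $O_\eps(\delta\Delta^2)$ operations take place in any window during the whole step.

A vertex is \emph{tired} once it has been auxiliary $\sqrt\delta\Delta$ times, and tired vertices will not be used as auxiliary vertices again. Hence a window contains $O_\eps(\sqrt\delta\Delta)$ tired vertices, and every vertex takes part in $O(\sqrt\delta\Delta)$ operations.

A vertex $w$ of a cell is \emph{usable} if all of the following hold:
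\begin{itemize}
\item $w$ is not tired;
\item $\alpha$ was neither seen nor reserved at $w$ at the end of Step~2;
\item either $w$ misses $\alpha$, or its $\alpha$-edge leads to a vertex $w'$ that is neither tired nor an outsider.
\end{itemize}
Each cell has at most $3\beta q$ unusable vertices. Indeed, at most $\beta q$ edges of color $\alpha$ join it to outsiders after Step~4, and (A) adds at most $\beta q$ more. The other exclusions concern $O_\eps(\sqrt\delta\Delta)$ vertices.

\begin{enumerate}[(A)]
\item Suppose an outsider $v$ misses $\alpha$, and $\alpha$ is not reserved at $v$. It still has $r-O_\eps(\delta\Delta)$ uncolored partner edges, which go to $O(1)$ cells. So one of them, $vw$, has a usable end $w$. Color $vw$ with $\alpha$, and uncolor $ww'$ if it exists. Repeat while there is such an outsider.

\item Root each tree of links, using the ground group as the root in the ground class. Going from the leaves of the tree toward the root, set switch $\alpha$ of the link from each group to its parent. Choose the setting for which an even number of vertices of the group's absorber miss $\alpha$. All outsiders now see $\alpha$. By~\eqref{eq:even}, this number is also even for the root absorber of each piece.

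\item Suppose two vertices $v,v^*$ of an absorber $Q$ miss $\alpha$. At least $q/2$ usable vertices of $Q$ are joined to both by uncolored free edges; call them \emph{candidates}.

If a candidate $w$ misses $\alpha$, color $vw$ with $\alpha$. Otherwise each candidate $w$ has an $\alpha$-edge $ww'$. If two candidates $w,x$ have light $w',x'$, uncolor $ww'$ and $xx'$, and color $vw$ and $v^*x$ with $\alpha$.

In the remaining case, at least $q/2-1$ of the vertices $w'$ lie in $O(1/\eps)$ absorbers. So $\Omega(\eps q)$ of them lie in one half of one absorber. Only $O(\sqrt\delta\Delta)$ free edges at each vertex are colored, so two of them, $w'$ and $x'$, are joined by an uncolored free edge. Uncolor $ww'$ and $xx'$, and color $vw$, $w'x'$, and $xv^*$ with $\alpha$.

In each case the number of vertices of $Q$ that miss $\alpha$ drops by two, and no other heavy vertex is affected. Repeat until all vertices of all absorbers see $\alpha$.
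\end{enumerate}

\paragraph{Step 6: completing the high colors.}
Consider first the uncolored edges that are not switch edges, are not partner edges, and do not lie inside an absorber. They form a graph of maximum degree $O(\sqrt\delta\Delta)$. Color them greedily with high colors, avoiding the colors seen or reserved at their ends. We also require that each color reach at most $\beta q$ vertices of each cell in this way. This excludes only $O(\sqrt\delta\Delta/\beta)$ further colors per cell, so the greedy choice succeeds.

Next treat the outsiders one at a time. An outsider has degree $\Delta$ and sees all low colors, and each unset switch through it uses two edges and two colors. So it has exactly as many uncolored partner edges as missing unreserved colors, and this number is at least $r/2$. Each of these edges excludes $O(\beta q)$ high colors at its other end. Each high color is seen or reserved at $O(\beta q)$ of the other ends, since they lie in $O(1)$ cells. By Observation~\ref{obs:hall}, we can color all these edges.

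Now set the remaining switches in increasing order, as in (B). All uncolored edges then lie inside absorbers. In each absorber $Q$, every color $\alpha<\Delta$ is missed by an even number of vertices. Each vertex of $Q$ misses as many colors as it has uncolored edges. So the total number of missing colors in $Q$ is even, and the color $\Delta$ is missed by an even number of vertices too.

The uncolored edges of $Q$ form a graph of minimum degree $(1-O(\beta))|Q|$. Only the $r\leq|Q|$ high colors are missed, each by $(1-O(\beta))|Q|$ vertices. Theorem~\ref{thm:keevash}, with $L(v)$ the set of colors missed by $v$, completes the coloring of $Q$. This proves Theorem~\ref{thm:extension}. \qed

\section{Computing the chromatic index}\label{sec:algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An overfull neighborhood forces $\chi'(G)=\Delta+1$. If $\Delta$ is odd, then $\chi'(G)=\Delta$ by Lemma~\ref{lem:labels}. If $\Delta$ is even and large and there is no overfull neighborhood, then $\chi'(G)=\Delta$ by Theorems~\ref{thm:outline} and~\ref{thm:extension}.
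\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Compute an interval model with sorted extremes in $O(n+m)$ time~\cite{BL}. If $\Delta$ is odd, return $\Delta$.

Suppose $\Delta<\Delta_0$. At most $\Delta^2$ edges cross each position of the list of vertices. Traverse the list while keeping the set of those $\Delta$-colorings of the crossing edges that extend to all earlier edges. This takes constant time per vertex and decides whether $\chi'(G)=\Delta$.

Suppose finally that $\Delta\geq\Delta_0$ is even. Scan the extremes from left to right, appending each extreme of $v$ to a list stored at every vertex of $N[v]$. One pass through the list of $u$ counts the pairs $a\prec b$ in $N[u]$. Return $\Delta+1$ if this count is less than $\Delta/2$ for some $u$ of degree $\Delta$, and return $\Delta$ otherwise. The total time is $O(n+m)$, and the answer is correct by Theorem~\ref{thm:main}.
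\end{proof}

\section{Further remarks}\label{sec:remarks}

Theorem~\ref{thm:main} leaves the conjecture of de Figueiredo, Meidanis, and de Mello open for interval graphs of small even degree. Our proof needs large cliques and cannot reach these cases. It would also be useful to have a practical algorithm that outputs an optimal coloring.

The natural next class is that of unit circular-arc graphs, for which Theorem~\ref{thm:main} is false as stated. A power of a long odd cycle is regular and has odd order, so it needs $\Delta+1$ colors although it has no overfull neighborhood. Two parts of our argument use the line. One is Lemma~\ref{lem:labels}, which disposes of odd $\Delta$. The other is the gluing in Theorem~\ref{thm:outline}, where the last junction does not have to agree with the first. We ask whether a circular-arc graph of large degree is $\Delta$-edge-colorable whenever every odd vertex set $Y$ spans at most $\Delta(|Y|-1)/2$ edges.

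For chordal graphs the pieces would be arranged along a tree. The first step there would be a version of Lemma~\ref{lem:junction} that controls the weights of more than two terminals.

\end{document}
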